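\documentclass[11pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm}
\allowdisplaybreaks
\def\rr{{\mathbb R}}
\def\cc{{\mathbb C}}
\def\rn{{\rr^n}}
\def\cn{{\cc^n}}
\def\ee{{\mathbb E}}
\def\cl{{\mathcal L}}
\def\cp{{\mathcal P}}
\def\ce{{\mathcal E}}
\def\db{\bar\partial}
\def\ls{\lesssim}
\def\gs{\gtrsim}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\cov}{Cov}
\DeclareMathOperator{\sgn}{sgn}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{\bf A dimension-free Jackson theorem for log-concave measures
and convexity along the complex heat flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}
\begin{minipage}{12cm}\small
\noindent{\bf Abstract.}
We prove Jackson's inequality in $L^q$, $1\le q\le2$, with an absolute
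constant, for every log-concave measure in every dimension. The error of
approximation by polynomials of degree $k$ is at most $CR_k/k$ times the
norm of the gradient, where $R_k^k$ is the $k$th central moment. In
particular, the rate on a convex body is $\mathrm{diam}/k$. For uniformly
log-concave measures the rate is $k^{-1/2}$, and this applies to the
Gaussian Lipschitz classes. The main tool is a convexity theorem for
$L^q$ spaces of entire functions along the heat flow in $\cn$.
\end{minipage}
\end{center}

\section{Introduction and main results}

Write $d\gamma=\pi^{-n/2}e^{-|x|^2}dx$ and $\cl=-\frac12\Delta+x\cdot\nabla$,
and let $P_t=e^{-t\sqrt\cl}$ be the Ornstein-Uhlenbeck Poisson semigroup.
For $0<\alpha<1$, Lipschitz classes adapted to $\gamma$ are defined by the
condition
\begin{equation}\label{lip}
\|\partial_tP_tg\|_{L^q(\gamma)}\le At^{\alpha-1},\qquad t>0;
\end{equation}
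see Gatto and Urbina \cite{GU} for $q=\infty$, and Pineda and Urbina
\cite{PU} for finite $q$. Liu and Sj\"ogren \cite{LS} identified the class
with $q=\infty$ in terms of a modulus of continuity, with constants that
depend on $n$.

Classical Lipschitz classes are also studied through their rate of
polynomial approximation, starting from Jackson's inequality. Let $\cp_k$
be the space of polynomials of degree at most $k$. For a probability measure
$\mu$ on $\rn$, we write $\|\cdot\|_q$ for the norm of $L^q(\mu)$ and set
$$E_k(g)_q=\inf_{Q\in\cp_k}\|g-Q\|_q.$$
For $\mu=\gamma$, Jackson's inequality reads
$E_k(g)_q\le Jk^{-1/2}\|\nabla g\|_q$. It is due to Freud when $n=1$; see
\cite{Lu}. For $q=2$, Hermite expansions show that $J$ is independent of
$n$. Eskenazis and Ivanisvili \cite{EI} showed that, for other $q$, the
existence of a dimension-free $J$ is equivalent to the Gaussian case of a
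question of Mendel and Naor \cite{MN} on tail spaces.

Our aim is a dimension-free inequality for all log-concave measures, where
neither an explicit kernel nor an explicit orthogonal basis is available. A
probability measure $d\mu=e^{-V}dx$, with $V:\rn\to(-\infty,\infty]$, will be
called \emph{$\kappa$-convex} if $V-\kappa|x|^2/2$ is convex. Thus $0$-convex
means log-concave, and $\gamma$ is $2$-convex. Let
$$R_k=\min_{x_0\in\rn}\Big(\int|x-x_0|^k\,d\mu(x)\Big)^{1/k}.$$

\begin{thm}\label{t1}
There is an absolute constant $C$ with the following property. Let $\mu$ be
a log-concave probability measure on $\rn$, let $1\le q\le2$ and $k\ge1$, and
let $g\in L^q(\mu)$ be locally Lipschitz.
\begin{enumerate}
\item[\rm(i)] If $\mu$ is $\kappa$-convex with $\kappa>0$, then
$$E_k(g)_q\le\frac C{\sqrt{\kappa k}}\,\|\nabla g\|_q.$$
\item[\rm(ii)] For every log-concave $\mu$,
$$E_k(g)_q\le\frac{CR_k}k\,\|\nabla g\|_q.$$
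\end{enumerate}
\end{thm}

In particular, on any convex body $K\subset\rn$,
\begin{equation}\label{body}
\inf_{Q\in\cp_k}\|g-Q\|_{L^q(K)}\le C\,\frac{\mathrm{diam}\,K}k\,
\|\nabla g\|_{L^q(K)},\qquad1\le q\le2.
\end{equation}
For approximation by constants, dimension-free bounds of this kind are due to
Payne and Weinberger \cite{PW}, Acosta and Dur\'an \cite{AD}, and Kannan,
Lov\'asz and Simonovits \cite{KLS}. The point of Theorem \ref{t1} is the
optimal decay in $k$. The higher-degree estimates on convex domains known to
us, such as that of Dekel and Leviatan \cite{DL}, have constants that depend
on $n$. Rates of polynomial approximation in $L^2$ for log-concave measures in
high dimension are studied by Bizeul and Klartag \cite{BK}, in connection with
regression.

In Section \ref{s6} we show that both rates are optimal in every dimension.
On the line, (ii) gives the best constant for each individual log-concave
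weight, up to an absolute factor.

The proof goes through the approximation of entire functions. Let $\zeta$ be
a random vector in $\cn$ with density $\pi^{-n}e^{-|z|^2}$. For entire $U$
and $s>0$, define
$$\|U\|_{q,s}=\Big(\int_\rn\ee\,|U(x+\sqrt s\,\zeta)|^q\,d\mu(x)\Big)^{1/q}.$$
This is the $L^q$ norm for the measure obtained by running the heat flow of
$\cn$ from $\mu$. The next result is an inequality of Bernstein-Walsh type.

\begin{thm}\label{t2}
Let $1\le q\le2$, $k\ge0$ and $s>0$, and let $U$ be entire. Then
\begin{equation}\label{bw}
E_k(U)_q\le(1+\kappa s)^{-(k+1)/2}\,\|U\|_{q,s}
\end{equation}
in each of the following cases:
\begin{enumerate}
\item[\rm(i)] $\mu$ is $\kappa$-convex;
\item[\rm(ii)] $\mu$ is log-concave, its support has diameter $D<\infty$,
and $\kappa=(k+1)/(16eD^2)$.
\end{enumerate}
\end{thm}

For large $s$, an estimate like \eqref{bw} comes from Taylor's formula.
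Theorem \ref{t1} needs very small $s$, and the passage from large to small
$s$ is made by our central result.

\begin{thm}\label{t3}
Let $\mu$ be $\kappa$-convex with $\kappa\ge0$ and compactly supported, and
let $1\le q\le2$. Let $\ell(U)=\int Uf\,d\mu$, where $0\ne f\in L^1(\mu)$,
and put
$$N(s)=\sup\{|\ell(U)|:\ U\text{ entire},\ \|U\|_{q,s}\le1\}.$$
Then $\log N(s)$ is a convex function of the variable
$t(s)=\kappa^{-1}\log(1+\kappa s)$, which is understood as $s$ when
$\kappa=0$.
\end{thm}

This resembles Berndtsson's theorem on the variation of Bergman kernels
\cite{Be}, but it is not a case of that theorem. Our weights are probability
densities, and the normalizing factor $s^{-n}$ destroys joint
plurisubharmonicity. It is this normalization that makes the estimates
dimension-free. We do borrow three ideas from that circle: bounding a second
variation by H\"ormander's estimate \cite{Be}; using $|U|^{q-2}$ as an
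admissible weight when $q\le2$, as in Berndtsson and P\u aun \cite{BP}; and
combining convexity with asymptotics, as in Berndtsson and Lempert \cite{BL}.

A related real-variable monotonicity in $L^2$ under Gaussian convolution was
found by Klartag and Putterman \cite{KP}. Complex Gaussian methods are also
used by Chen, Chewi, Lu and Zhang \cite{CCLZ}, who prove the companion
Bernstein-Markov inequality for $\gamma$ and exponents $p\ge2$.

We state two consequences. Here $\mu^+(B)$ is the Minkowski boundary measure
of a Borel set $B$.

\begin{cor}\label{c4}
Let $k\ge1$.
\begin{enumerate}
\item[\rm(i)] If $1<q\le2$ and $g\in L^q(\gamma)$ satisfies \eqref{lip}, then
$E_k(g)_q\le C(q,\alpha)Ak^{-\alpha/2}$.
\item[\rm(ii)] For $\mu$ log-concave, $E_k(\chi_B)_1\le CR_k\,\mu^+(B)/k$.
For $\mu$ $\kappa$-convex with $\kappa>0$,
$E_k(\chi_B)_1\le C\mu^+(B)/\sqrt{\kappa k}$.
\end{enumerate}
\end{cor}

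Thus degree $O(\gamma^+(B)^2\varepsilon^{-2})$ suffices to approximate a set
within $\varepsilon$ in $L^1(\gamma)$. Klivans, O'Donnell and Servedio
\cite{KOS} had $\varepsilon^{-4}$, and Pesenti, Slot and Wiedmer \cite{PSW}
reached $\varepsilon^{-2}$ up to logarithms. By \cite[Theorem 1]{EI} and
Meyer's inequalities \cite{Me}, Theorem \ref{t1}(i) also yields
$\|\cl f\|_{L^p(\gamma)}\ge c_pk\|f\|_{L^p(\gamma)}$ for $2\le p<\infty$ and
polynomials $f$ orthogonal to $\cp_{k-1}$. We do not obtain the corresponding
inequality on the Hamming cube, which is the original setting of \cite{MN},
and we do not treat Jackson's inequality for $q>2$. Theorems \ref{t2} and
\ref{t3} are false for $q>2$.

The symbols $\ls$, $\gs$ and $\simeq$ hide absolute constants, except in
Section \ref{s5}. We write $z=x+iy$, $\partial_j=\partial/\partial z_j$,
$\db_j=\partial/\partial\bar z_j$ and $u\cdot v=\sum u_jv_j$, while
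$\langle\cdot,\cdot\rangle$ is the Hermitian product.

Section \ref{s2} collects some tools and approximates a smooth function by
entire ones. Theorem \ref{t1} is deduced from Theorem \ref{t2} in Section
\ref{s3}, and Theorem \ref{t2} from Theorem \ref{t3} in Section \ref{s4}.
Section \ref{s5} proves Theorem \ref{t3}, and Section \ref{s6} concerns
sharpness.

\section{Auxiliary results}\label{s2}

We use H\"ormander's $L^2$ estimate in the following form; see \cite{Ho} and
\cite{De}.

\begin{lem}\label{hor}
Let $\psi$ be smooth and real on $\cn$, and assume that
$(\partial_i\db_j\psi)\ge H$, where $H$ is a continuous field of positive
definite real symmetric matrices. Let $F$ be a smooth function for which the
right-hand side below is finite. Then there is an entire function $V$ with
$$\int_\cn|F-V|^2e^{-\psi}\le\int_\cn\langle H^{-1}\db F,\db F\rangle\,e^{-\psi}.$$
\end{lem}

\begin{lem}\label{caf}
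Let $\nu$ be $\kappa$-convex with $\kappa>0$, and let $g$ be real, smooth and
Lipschitz on the support of $\nu$. For $1\le q\le2$ and unit vectors $\theta$,
$$\Big\|g-\int g\,d\nu\Big\|_{L^q(\nu)}\le\frac\pi{2\sqrt\kappa}
\|\nabla g\|_{L^q(\nu)},\qquad
|\cov_\nu(g,\theta\cdot x)|\le\frac1\kappa\int|\nabla g|\,d\nu.$$
In particular, the covariance matrix of $\nu$ is at most $\kappa^{-1}I$.
\end{lem}

\begin{proof}
By Caffarelli's theorem \cite{Ca}, $\nu$ is the image of the standard Gaussian
measure under a $\kappa^{-1/2}$-Lipschitz map. For the standard Gaussian
measure, the first inequality is Pisier's \cite{Pi}. One also has
$|\cov(F_1,F_2)|\le\|\nabla F_1\|_1\|\nabla F_2\|_\infty$, because
$\cov(F_1,F_2)=\int_0^1\ee\,\nabla F_1(G)\cdot\nabla F_2(G_r)\,dr$, where $G$
and $G_r$ are standard Gaussian vectors with correlation $r$. Composing with
the map gives the lemma.
\end{proof}

\begin{lem}\label{fock}
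Let $U$ be entire, $x\in\rn$ and $q\ge1$. Then
$\ee|U(x+\sqrt s\zeta)|^q$ is nondecreasing in $s\ge0$, and
\begin{equation}\label{point}
|U(x+z)|^q\le e^{|z|^2/s}\,\ee|U(x+\sqrt s\,\zeta)|^q,\qquad z\in\cn,\ s>0.
\end{equation}
\end{lem}

\begin{proof}
The first claim holds since $|U|^q$ is subharmonic. For the second, average
the subharmonic function $u\mapsto|U(x+z+u)|^qe^{-2\re\langle u,z\rangle/s}$
against $(\pi s)^{-n}e^{-|u|^2/s}du$.
\end{proof}

\begin{prop}\label{ent}
Let $\mu$ be log-concave with compact support, $g$ real and smooth,
$1\le q\le2$ and $s>0$. There is an entire function $U$ such that
\begin{equation}\label{approx}
\Big(\int\ee\,|U(x+\sqrt s\,\zeta)-g(x)|^q\,d\mu(x)\Big)^{1/q}
\ls\sqrt s\,\|\nabla g\|_q.
\end{equation}
\end{prop}

\begin{proof}
Let $X$ have law $\mu$, and let $G$ and $G'$ be standard Gaussian vectors in
$\rn$, all three independent. Put
$$Y=X+\sqrt s\,G,\qquad Z=Y+i\sqrt{s/2}\,G'.$$
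The conditional law $\nu_x$ of $X$ given $Y=x$ is proportional to
$e^{-|x-u|^2/2s}d\mu(u)$, so it is $s^{-1}$-convex. Fix $\eta>0$ and define
$$g_s(x)=\int g\,d\nu_x,\qquad W(x)=\int(|\nabla g|+\eta)\,d\nu_x.$$
Since $\nabla g_s(x)=s^{-1}\cov_{\nu_x}(g,u)$, Lemma \ref{caf} gives
\begin{equation}\label{gs}
|\nabla g_s|\le W,\qquad
\ee|g(X)-g_s(Y)|^q\ls s^{q/2}\|\nabla g\|_q^q.
\end{equation}
The Hessian of $\log W$ equals $s^{-2}$ times the difference between a
covariance matrix and that of $\nu_x$. It is therefore at least $-s^{-1}I$.

The density of $Z$ is $e^{-\varphi(x)-|y|^2/s}$ with $\varphi$ convex. Hence
$$\psi=\varphi(x)+|y|^2/s+(2-q)\log W(x)$$
satisfies $(\partial_i\db_j\psi)\ge(4s)^{-1}I$. Lemma \ref{hor}, with
$F(z)=g_s(x)$, provides an entire $V$ for which
$$\ee\big[|V(Z)-g_s(Y)|^2\,W(Y)^{q-2}\big]\le s\,\ee\,W(Y)^q.$$
By the inequalities of H\"older and Jensen,
$$\ee|V(Z)-g_s(Y)|^q\le s^{q/2}\,\ee\,W(Y)^q
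\le s^{q/2}\big\||\nabla g|+\eta\big\|_q^q.$$
We may assume that $\|\nabla g\|_q>0$, and we take $\eta=\|\nabla g\|_q$.
Together with \eqref{gs}, this yields
\begin{equation}\label{VZ}
\ee|V(Z)-g(X)|^q\ls s^{q/2}\|\nabla g\|_q^q.
\end{equation}

Because $\mu$ has compact support, \eqref{VZ} and the submean property on unit
balls show that $|V(z)|\le M\exp(|x|^2/2s+|y|^2/s+M|z|)$ for some $M$. So
$U(z)=\ee\,V(z+\sqrt{s/2}\,G)$ converges locally uniformly and is entire. The
pair $(X,Z)$ has the same law as $(X,X+\sqrt s\,\zeta+\sqrt{s/2}\,G)$ with
$\zeta$ independent of $X$ and $G$. Thus \eqref{approx} follows from
\eqref{VZ} by Jensen's inequality.
\end{proof}

\section{Proof of Theorem \ref{t1}}\label{s3}

In this section Theorem \ref{t2} is taken for granted. We may suppose that $g$
is real and that $\|\nabla g\|_q<\infty$.

\begin{prop}\label{comp}
Let $\mu$ be log-concave with compact support, and let $k\ge1$. If \eqref{bw}
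holds with some $\kappa>0$ for all $s$ and $U$, then
$E_k(g)_q\ls(\kappa k)^{-1/2}\|\nabla g\|_q$ for all locally Lipschitz $g$.
\end{prop}

\begin{proof}
By mollification, we can take $g$ smooth. Let $\lambda=\kappa(k+1)$ and
$s_j=2^j/\lambda$ for $j\ge0$, and let $U_j$ be given by Proposition \ref{ent}
with $s=s_j$. Lemma \ref{fock}, applied to $U_j-g(x)$ for each $x$, shows that
$$\|g-U_0\|_q\ls\sqrt{s_0}\,\|\nabla g\|_q,\qquad
\|U_j-U_{j+1}\|_{q,s_j}\ls\sqrt{s_j}\,\|\nabla g\|_q.$$
Since $k\ge1$, Bernoulli's inequality gives
$(1+\kappa s_j)^{(k+1)/2}\ge2^{j-1}$. Hence \eqref{bw} implies
$$E_k(U_j-U_{j+1})_q\ls2^{-j/2}\lambda^{-1/2}\|\nabla g\|_q.$$
It also implies
$E_k(U_j)_q\ls2^{-j}(\|g\|_q+\sqrt{s_j}\,\|\nabla g\|_q)$, which tends to $0$.
Now $E_k(\cdot)_q$ is a seminorm, and we sum over $j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
The normalized restriction of a $\kappa$-convex measure to a ball $B$ is
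$\kappa$-convex. So in case (i), Theorem \ref{t2}(i) and Proposition
\ref{comp} give $Q_B\in\cp_k$ with
$$\|g-Q_B\|_{L^q(B,\mu)}\ls(\kappa k)^{-1/2}\|\nabla g\|_q.$$
As $B$ increases to $\rn$, the $Q_B$ stay bounded in the finite-dimensional
space $\cp_k$. A convergent subsequence and Fatou's lemma prove (i).

In the same way, Theorem \ref{t2}(ii) shows for any log-concave $\mu$ and any
ball $B$ that
\begin{equation}\label{ball}
\inf_{Q\in\cp_k}\|g-Q\|_{L^q(B,\mu)}\ls\frac{\mathrm{diam}\,B}k\,\|\nabla g\|_q.
\end{equation}
This already contains \eqref{body}. To obtain (ii), we must control both $g$
and $Q$ outside a ball.

Translate so that the minimum defining $R_k$ is attained at $0$, and let
$\rho=e^2R_k$. We need four known facts about log-concave measures. The first
is Borell's lemma \cite{Bor}: if $K$ is symmetric and convex with
$\mu(K)=\theta$, then $1-\mu(tK)\le\theta((1-\theta)/\theta)^{(t+1)/2}$ for
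$t\ge1$. Since $\mu\{|x|>\rho\}\le e^{-2k}$, it gives
\begin{equation}\label{tail}
\mu\{|x|>t\rho\}\le e^{-kt/2},\qquad t\ge1.
\end{equation}
The second is the Cheeger inequality
$\mu^+(A)\gs\min\{\mu(A),1-\mu(A)\}/R_1$ of \cite{KLS}. After a median has
been subtracted from $g$, it implies
\begin{equation}\label{poin}
\|g\|_q\ls\rho\,\|\nabla g\|_q.
\end{equation}
The third is Bobkov's inequality \cite{Bo}: for Borel sets $A$ and $r>0$,
\begin{equation}\label{bob}
2r\mu^+(A)\ge\mu(A)\log\frac1{\mu(A)}+\log\mu\{|x|\le r\}.
\end{equation}
The fourth is the moment comparison $\|Q\|_4\le C_0^k\|Q\|_1$ for $Q\in\cp_k$,
with $C_0$ absolute; see \cite{CW}.

Suppose that $\mu(A)=e^{-j}$ with $j\ge k$, and take $r=4j\rho/k$ in
\eqref{bob}. By \eqref{tail}, the right-hand side is at least
$je^{-j}-2e^{-2j}\ge je^{-j}/4$. Thus
$$\mu^+(A)\ge\frac k{32\rho}\,\mu(A)\qquad\text{whenever }\mu(A)\le e^{-k}.$$
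Let $h=g\chi$, where $\chi$ is $\rho^{-1}$-Lipschitz, $0\le\chi\le1$, $\chi=0$
for $|x|\le2\rho$ and $\chi=1$ for $|x|\ge3\rho$. By \eqref{tail}, the set
$\{h\ne0\}$ has measure at most $e^{-k}$. The coarea inequality for $|h|^q$
and H\"older's inequality then give $\|h\|_q\ls(\rho/k)\|\nabla h\|_q$. In
view of \eqref{poin},
\begin{equation}\label{out}
\|g\|_{L^q(\{|x|>3\rho\},\mu)}\ls\frac\rho k\,\|\nabla g\|_q.
\end{equation}

Now fix an absolute $t\ge3$ with $C_0e^{-t/8}\le e^{-1}$. Let
$B=\{|x|\le t\rho\}$, and let $Q$ attain the infimum in \eqref{ball}. Then
$\|Q\|_{L^q(B,\mu)}\le2\|g\|_q$. Since $q\le2$,
$$\|Q\|_{L^q(B^c,\mu)}\le\mu(B^c)^{1/4}\|Q\|_4\le e^{-k}\|Q\|_q.$$
It follows that
$\|Q\|_{L^q(B^c,\mu)}\ls e^{-k}\|g\|_q\ls(\rho/k)\|\nabla g\|_q$. Adding this
to \eqref{ball} and \eqref{out}, we obtain (ii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{c4}]
In (i), $\|g-P_tg\|_q\le At^\alpha/\alpha$, and Meyer's inequality \cite{Me}
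gives $\|\nabla P_tg\|_q\le C(q)\|\partial_tP_tg\|_q\le C(q)At^{\alpha-1}$.
Theorem \ref{t1}(i) extends by density to $W^{1,q}(\gamma)$, and we apply it
to $P_tg$ with $t=k^{-1/2}$. For (ii), apply Theorem \ref{t1} with $q=1$ to
$(1-\mathrm{dist}(\cdot,B)/\varepsilon)_+$ and let $\varepsilon\to0$ along a
suitable sequence.
\end{proof}

\section{Proof of Theorem \ref{t2}}\label{s4}

Here we assume Theorem \ref{t3}. By exhaustion with balls, as in Section
\ref{s3}, it is enough to consider $\mu$ with compact support, of diameter $D$
say. Write $m=k+1$.

By the Hahn-Banach theorem, $E_k(U)_q$ is the supremum of $|\int Uf\,d\mu|$
over those $f$ in the unit ball of $L^{q'}(\mu)$ which annihilate $\cp_k$. Fix
such an $f\ne0$, and let $N$ be as in Theorem \ref{t3}. We have to prove that
$N(s)\le(1+\kappa s)^{-m/2}$.

Lemma \ref{fock} shows that $N\le1$. We use the convexity of $\log N$ between
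$s_0$ and $S$, and let $s_0\to0$, to get
\begin{equation}\label{interp}
N(s)\le N(S)^{t(s)/t(S)},\qquad0<s\le S.
\end{equation}

Next we estimate $N(S)$ for large $S$. Let $\|U\|_{q,S}\le1$, and choose $x_0$
in the support of $\mu$ with $\ee|U(x_0+\sqrt S\zeta)|^q\le1$. By
\eqref{point}, $|U(x_0+z)|\le e^{|z|^2/S}$. Expand $U(x_0+z)=\sum_jU_j(z)$ in
homogeneous polynomials. For $|z|\le D$ and $j\ge m$, Cauchy's estimate gives
$$|U_j(z)|\le\inf_{r>0}r^{-j}e^{r^2D^2/S}
=\Big(\frac{2eD^2}{jS}\Big)^{j/2}\le4^{-j}\Big(\frac{S_*}S\Big)^{j/2},$$
where $S_*=32eD^2/m$. The terms with $j<m$ are annihilated by $f$. Summing the
others, we find
\begin{equation}\label{large}
N(S)\le e^{-m}(S_*/S)^{m/2},\qquad S\ge S_*.
\end{equation}

In case (i), we may assume $\kappa>0$. Insert \eqref{large} in \eqref{interp}
and let $S\to\infty$. Since $\log S/\log(1+\kappa S)\to1$, the result is
$N(s)\le(1+\kappa s)^{-m/2}$.

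In case (ii), $\kappa=2/S_*$. For $s\ge S_*$, the claim follows from
\eqref{large}, because $e^2s/S_*\ge1+\kappa s$. For $s<S_*$, we use only that
$\mu$ is $0$-convex, so that \eqref{interp} holds with $t(s)=s$. This gives
$N(s)\le e^{-ms/S_*}\le(1+\kappa s)^{-m/2}$.\hfill$\square$

\section{Proof of Theorem \ref{t3}}\label{s5}

The convexity will be obtained by perturbing an extremal function. The
implicit constants in this section serve only to justify limits. They may
depend on $n$, $\mu$, $f$, $s$, $\varepsilon$ and the extremal function, but
not on the parameters $\delta$, $R$, $\eta$ and $\tau$ introduced below.

Let $X$ have law $\mu$ and be independent of $\zeta$. The density of
$Z=X+\sqrt s\,\zeta$ is
$$p(z)=p_s(z)=\int k_s(z-u)\,d\mu(u),\qquad k_s(z)=(\pi s)^{-n}e^{-|z|^2/s}.$$
The conditional law of $X$ given $Z=z$ is proportional to
$e^{(2x\cdot u-|u|^2)/s}d\mu(u)$, which is $(\kappa+2/s)$-convex. Denote its
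mean by $m(z)$ and its covariance matrix by $s\Gamma(z)$. The function $m$ is
bounded, and Lemma \ref{caf} gives
\begin{equation}\label{gam}
0\le\Gamma\le(2+\kappa s)^{-1}I.
\end{equation}
This is the only use of the convexity of $\mu$. Differentiating under the
integral sign, one finds
\begin{equation}\label{ids}
\db_jm_i=\Gamma_{ij},\qquad
(-\partial_i\db_j\log p)=\frac{I-\Gamma}s,\qquad
(z_j-m_j)\,p=-s\,\db_jp.
\end{equation}
Let $r(z)=(1+|z|^2)^{1/2}$. The derivatives of $p$ of order $d$ are
$O(r^dp)$.

We replace $|u|^q$ by a smooth function. Let $\beta=q/2$ and $\varepsilon>0$,
and set
$$\Phi(u)=h(|u|^2),\qquad
h(v)=\beta\int_0^v\frac{(\sigma+\varepsilon)^\beta-\varepsilon^\beta}\sigma\,d\sigma,
\qquad u\in\cc.$$
With $\langle u\rangle=(|u|^2+\varepsilon)^{1/2}$, we have
$$\Phi_u=h'(|u|^2)\,\bar u,\qquad
\Phi_{u\bar u}=\omega(u):=\beta^2\langle u\rangle^{q-2}.$$
Since $q\le2$, \emph{the function $-\log\omega(U)$ is plurisubharmonic for
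every entire $U$}. The definition of $h$ also gives
\begin{equation}\label{elem}
\omega\le h'(|u|^2)\le2\omega,\qquad|u|^2\omega\le\Phi\le|u|^q,\qquad
|\Phi_{uu}|\le3\omega.
\end{equation}
Moreover,
\begin{equation}\label{rem}
|\Phi(u+v)-\Phi(u)-2\re(\Phi_u(u)v)|\ls\omega(u)|v|^2,\qquad u,v\in\cc.
\end{equation}
Indeed, for $|v|\le\langle u\rangle/2$ this is Taylor's formula, and otherwise
each term on the left is $\ls|v|^q\ls\omega(u)|v|^2$.

Define
$$J(s)=\inf\Big\{\int_\cn\Phi(U)\,p_s-\log|\ell(U)|:\ U\text{ entire}\Big\}.$$
If $\Phi(u)$ were $|u|^q$, homogeneity would give $J=c_q-\log N$ with a
constant $c_q$. By scaling, $h(v)/v^\beta$ depends only on $v/\varepsilon$,
and it tends to $1$ as $v/\varepsilon\to\infty$. So for each $b>1$ one has
$\Phi(u)\le|u|^q\le b\,\Phi(u)+C_b\varepsilon^\beta$. Therefore
$J\to c_q-\log N$ pointwise as $\varepsilon\to0$, and it suffices to prove
that $J$ is a concave function of $t(s)$ for fixed $\varepsilon$.

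The functional $\ell$ is continuous for locally uniform convergence, and
$|\ell(U)|\ls\|U\|_{q,s}$. It does not vanish on all polynomials, so $J$ is
finite. Minimizing sequences are bounded in norm and thus form normal
families. By Fatou's lemma, the infimum is attained, and the same argument
shows that $J$ is lower semicontinuous.

Fix $s$ and a minimizer $U$. Write $a=(\partial_1U,\dots,\partial_nU)$,
$\omega=\omega(U)$ and $\Phi_u=\Phi_u(U)$. The Euler-Lagrange equation is
\begin{equation}\label{EL}
\int\Phi_uV\,p=\frac{\ell(V)}{2\ell(U)}
\qquad\text{for entire }V\text{ with }\|V\|_{q,s}<\infty.
\end{equation}
It applies in particular when $\int|V|^2\omega\,p<\infty$, by H\"older's
inequality.

We first show that $U$ has some room to spare at infinity. The argument is a
weighted $\db$ estimate of the type used by Delin \cite{Del}.

\begin{lem}\label{decay}
For some $\delta>0$,
$$\int\big(\langle U\rangle^q+\omega|a|^2\big)\,e^{\delta r}p<\infty.$$
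\end{lem}

\begin{proof}
For $R\ge1$, let $\psi=\delta r/(1+r/R)$. This function is bounded, and its
first and second derivatives are $O(\delta)$ uniformly in $R$. Put
$$I_R=\int e^{2\psi}|U|^2\omega\,p<\infty.$$
For small $\delta$, \eqref{gam} and \eqref{ids} show that the complex Hessian
of $2\psi-\log\omega-\log p$ is at least $(4s)^{-1}I$. Lemma \ref{hor},
applied to $F=e^{2\psi}U$, gives an entire $V$ with
$$\int|F-V|^2e^{-2\psi}\omega\,p\ls\delta^2I_R.$$
Hence $\int|V|^2e^{-2\psi}\omega\,p\ls I_R$. So \eqref{EL} applies to $V$, and
$|\ell(V)|\ls I_R^{1/2}$ by the submean property. On the other hand,
\eqref{elem} and the Cauchy-Schwarz inequality yield
$$\re\int\Phi_uV\,p\ge I_R-2\int|U|\,|F-V|\,\omega\,p\ge I_R/2$$
if $\delta$ is small enough. Thus $I_R\ls1$. We let $R\to\infty$ and use
$\langle U\rangle^q\ls|U|^2\omega+1$, to conclude that
$\int\langle U\rangle^qe^{2\delta r}p<\infty$.

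Finally, $\omega|a|^2=\sum_j\partial_j\db_j\Phi(U)$. Multiply by
$e^{\delta r}p$ and by a standard cutoff at a large radius, and integrate by
parts twice. This gives
$\int\omega|a|^2e^{\delta r}p\ls\int\Phi(U)\,r^2e^{\delta r}p<\infty$.
\end{proof}

Let $\ce=s\int\omega|a|^2p$. Suppose that $W$ is entire and satisfies
\begin{equation}\label{Wdec}
\int|W|^2e^{\eta r}\omega\,p<\infty\qquad\text{for some }\eta>0.
\end{equation}
For small $\tau\in\cc$, we test $J(se^{\re\tau})$ with
$U_\tau(z)=(U+\tau W)(e^{-\tau/2}z)$. So we put
$$\mathcal J(\tau)=\int\Phi(U_\tau)\,p_{se^{\re\tau}}-\log|\ell(U_\tau)|.$$
Then $\mathcal J(\tau)\ge J(se^{\re\tau})$, with equality at $\tau=0$.

\begin{lem}\label{expand}
As $\tau\to0$,
$$\mathcal J(\tau)=J(s)+\ce\re\tau+\mathcal Q(W)|\tau|^2+\re(b\tau^2)+o(|\tau|^2)$$
for some $b\in\cc$, where
$$4\mathcal Q(W)=\int|2W-m\cdot a|^2\omega\,p
+s\int\langle\Gamma a,a\rangle\,\omega\,p.$$
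\end{lem}

\begin{proof}
The law of $\zeta$ is invariant under multiplication by unimodular numbers.
Therefore
$$\int\Phi(U_\tau)\,p_{se^{\re\tau}}=\int\Phi(U+\tau W)\,\tilde p_\tau,\qquad
\tilde p_\tau(z)=\int k_s(z-e^{-\tau/2}u)\,d\mu(u).$$
Since $\mu$ has compact support, the $\tau$-derivatives of $\tilde p_\tau$ of
order at most $3$ are $O(r^3e^{M|\tau|r}p)$ for some $M$. By \eqref{rem},
Lemma \ref{decay} and \eqref{Wdec}, dominated convergence allows us to expand
both factors to second order under the integral sign. The same bounds justify
the integrations by parts below. At $\tau=0$,
$$\partial_\tau\tilde p=\frac12\sum_j\partial_j(m_jp),\qquad
\partial_\tau\partial_{\bar\tau}\tilde p
=\frac14\sum_{i,j}\partial_i\db_j\big((m_im_j+s\Gamma_{ij})\,p\big).$$

The function $\ell(U_\tau)$ is holomorphic and nonzero near $0$. So
$\log|\ell(U_\tau)|$ is harmonic and has no $|\tau|^2$ term. The coefficient
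of $|\tau|^2$ in $\mathcal J$ is thus
\begin{align*}
&\int\omega|W|^2p+2\re\int\Phi_uW\,\partial_{\bar\tau}\tilde p
+\int\Phi(U)\,\partial_\tau\partial_{\bar\tau}\tilde p\\
&\qquad=\int\Big(|W|^2-\re\big(W\,\overline{m\cdot a}\big)
+\frac14|m\cdot a|^2+\frac s4\langle\Gamma a,a\rangle\Big)\omega\,p,
\end{align*}
which is $\mathcal Q(W)$. The coefficient of $\tau$ is
$$\int\Phi_u\Big(W-\frac12\,m\cdot a\Big)p
-\frac{\ell(W-\frac12\,z\cdot a)}{2\ell(U)}.$$
By Lemma \ref{decay}, we may use \eqref{EL} with $V=W-\frac12z\cdot a$.
Together with \eqref{ids}, this shows that the coefficient equals
$$\frac12\int\Phi_u\,(z-m)\cdot a\;p
=-\frac s2\sum_j\int\Phi_ua_j\,\db_jp=\frac\ce2.$$
Since $\mathcal J$ is real, the linear term is $\ce\re\tau$.
\end{proof}

The next estimate is the heart of the proof.

\begin{prop}\label{key}
The infimum of $4\mathcal Q(W)$ over entire $W$ satisfying \eqref{Wdec} is at
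most $\ce/(1+\kappa s)$.
\end{prop}

\begin{proof}
Let $0<\eta<\delta$ be small. By \eqref{gam} and \eqref{ids}, the complex
Hessian of $-\log p-\log\omega-\eta r$ is at least
$(1-M\eta)(I-\Gamma)/s$, with $M$ independent of $\eta$. Also,
$\db(m\cdot a)=\Gamma a$, since $a$ is holomorphic. Lemma \ref{hor} gives an
entire $W$ with
$$\int|2W-m\cdot a|^2e^{\eta r}\omega\,p\le\frac s{1-M\eta}
\int\langle\Gamma^2(I-\Gamma)^{-1}a,a\rangle\,e^{\eta r}\omega\,p.$$
By Lemma \ref{decay}, the right-hand side is finite and $W$ satisfies
\eqref{Wdec}. Letting $\eta\to0$, we see that
$$\inf_W4\mathcal Q(W)\le
s\int\big\langle\big(\Gamma^2(I-\Gamma)^{-1}+\Gamma\big)a,a\big\rangle\,\omega\,p
=s\int\langle\Gamma(I-\Gamma)^{-1}a,a\rangle\,\omega\,p.$$
It remains to observe that $\Gamma(I-\Gamma)^{-1}\le(1+\kappa s)^{-1}I$, by
\eqref{gam}.
\end{proof}

We can now finish the proof. Suppose that $J$, as a function of $t$, lies
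strictly below its chord somewhere in an interval $[t_1,t_2]$. Add to the
chord a small positive multiple of $(t-t_1)(t-t_2)$. This produces a
polynomial $\chi$ with $\chi''>0$ such that $J-\chi$ vanishes at the endpoints
and takes a negative value. By lower semicontinuity, $J-\chi$ has a minimum at
an interior point $t(s)$. We apply the preceding results at this $s$.

Let $\Theta(\sigma)=\chi(t(se^\sigma))$ and $c=s/(1+\kappa s)$. At $\sigma=0$,
the function $t(se^\sigma)$ has first derivative $c$ and second derivative
$c/(1+\kappa s)$. Hence
$$\Theta''(0)=\chi''c^2+\frac{\Theta'(0)}{1+\kappa s}.$$
For each $W$ satisfying \eqref{Wdec}, the function
$\mathcal J(\tau)-\Theta(\re\tau)$ has a local minimum at $\tau=0$. Its linear
term must vanish, so $\Theta'(0)=\ce$ by Lemma \ref{expand}. Averaging over
small circles $|\tau|=\mathrm{const}$ then gives
$$4\mathcal Q(W)\ge\Theta''(0)=\chi''c^2+\frac\ce{1+\kappa s}.$$
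This contradicts Proposition \ref{key}. So $J$ is concave in $t$, and Theorem
\ref{t3} follows.\hfill$\square$

\section{Sharpness arguments}\label{s6}

\begin{thm}\label{t6}
\begin{enumerate}
\item[\rm(a)] Let $n=1$, $1\le q\le2$ and $k\ge1$. For every log-concave $\mu$,
the best constant $J$ in $E_k(g)_q\le J\|g'\|_q$ satisfies $J\simeq R_k/k$.
\item[\rm(b)] In each dimension, both estimates of Theorem \ref{t1} are
optimal up to absolute factors.
\item[\rm(c)] For $q=2$, equality can occur in Theorem \ref{t2}(i) for all $k$
and $s$. For $q>2$, Theorem \ref{t2}(i) and Theorem \ref{t3} fail.
\end{enumerate}
\end{thm}

\begin{proof}
In (a), only the lower bound remains. After a translation, the density is
$ce^{-V}$, with $V$ convex and lower semicontinuous and $\min V=V(0)=0$. Let
$L$ be the length of the interval $I=\{V\le k\}$. By convexity, $V\le1$ on
$k^{-1}I$, so that $c\le ek/L$. Also, $V(x)\ge k|x|/L$ for $|x|>L$. Therefore
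$$R_k^k\le L^k+2c\int_0^\infty x^ke^{-kx/L}dx\le(1+2e)L^k,$$
and $R_k\ls L$.

We may assume that $[0,L/2]\subset I$, and then $0\le V'\le4k/L$ on $[0,L/4]$.
Divide $[0,L/4]$ into $k+2$ intervals $I_j$ of equal length $d\simeq L/k$. On
each of them, $V$ varies by at most $1$. Since $\dim\cp_k=k+1$, there is a
real nonzero $f=\sum c_j\chi_{I_j}$ which annihilates $\cp_k$. Let $\phi_j$ be
the tent function of height $1$ on $I_j$. If $q>1$, put
$g=\sum|c_j|^{q'-1}(\sgn c_j)\phi_j$. If $q=1$, put $g=(\sgn c_j)\phi_j$ for a
$j$ that maximizes $|c_j|$. In both cases
$\int fg\,d\mu\gs d\,\|f\|_{q'}\|g'\|_q$. Thus $E_k(g)_q\gs d\,\|g'\|_q$,
which proves (a).

For (b), let $\mu=\mu_1\otimes\nu$ with $\mu_1$ on $\rr$, and let $g$ depend
only on $x_1$. Integration with respect to $\nu$ maps $\cp_k$ into $\cp_k$ and
is a contraction in $L^q$. So the lower bound in (a) for $\mu_1$ persists. For
Theorem \ref{t1}(i), take both factors Gaussian with variance $1/\kappa$, so
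that $\mu_1$ has $R_k\simeq\sqrt{k/\kappa}$. For Theorem \ref{t1}(ii), take
$\nu$ uniform on a small ball.

In (c), let $\mu$ be the standard Gaussian measure on $\rr$, so that
$\kappa=1$. One has $\|U\|_{2,s}^2=\sum_js^j\|U^{(j)}\|_2^2/j!$. For the
Hermite polynomial of degree $k+1$, this equals $(1+s)^{k+1}\|U\|_2^2$, and
\eqref{bw} is an equality.

If $q>2$, take $k=0$ and $U(z)=z$ in \eqref{bw}, and let $s\to\infty$. We would
get $\ee|G|^q\le\ee|\zeta|^q$ for a standard Gaussian variable $G$. But $G$ has
the law of $\sqrt2\,|\zeta|\cos\theta$, with $\theta$ uniform and independent
of $|\zeta|$, and $\ee|\sqrt2\cos\theta|^q>1$. So Theorem \ref{t2}(i) fails.
The deduction in Section \ref{s4} is valid for every $q\ge1$, and therefore
Theorem \ref{t3} fails too.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{AD} G. Acosta and R. G. Dur\'an, An optimal Poincar\'e inequality in
$L^1$ for convex domains, Proc. Amer. Math. Soc. 132 (2004).

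\bibitem{Be} B. Berndtsson, Subharmonicity properties of the Bergman kernel
and some other functions associated to pseudoconvex domains, Ann. Inst.
Fourier 56 (2006).

\bibitem{BL} B. Berndtsson and L. Lempert, A proof of the Ohsawa-Takegoshi
theorem with sharp estimates, J. Math. Soc. Japan 68 (2016).

\bibitem{BP} B. Berndtsson and M. P\u aun, Bergman kernels and subadjunction,
preprint, 2010.

\bibitem{BK} P. Bizeul and B. Klartag, Entropy and learning of Lipschitz
functions under log-concave measures, preprint, 2025.

\bibitem{Bo} S. G. Bobkov, Isoperimetric and analytic inequalities for
log-concave probability measures, Ann. Probab. 27 (1999).

\bibitem{Bor} C. Borell, Convex measures on locally convex spaces, Ark. Mat.
12 (1974).

\bibitem{Ca} L. A. Caffarelli, Monotonicity properties of optimal
transportation and the FKG and related inequalities, Comm. Math. Phys. 214
(2000).

\bibitem{CW} A. Carbery and J. Wright, Distributional and $L^q$ norm
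inequalities for polynomials over convex bodies in $\rn$, Math. Res. Lett. 8
(2001).

\bibitem{CCLZ} F. Chen, S. Chewi, J. Lu and M. S. Zhang, Sharp Gaussian
divergence and Bernstein-Markov inequalities, arXiv:2609.32851.

\bibitem{DL} S. Dekel and D. Leviatan, The Bramble-Hilbert lemma for convex
domains, SIAM J. Math. Anal. 35 (2004).

\bibitem{Del} H. Delin, Pointwise estimates for the weighted Bergman
projection kernel in $\cn$, using a weighted $L^2$ estimate for the $\db$
equation, Ann. Inst. Fourier 48 (1998).

\bibitem{De} J.-P. Demailly, Estimations $L^2$ pour l'op\'erateur $\db$ d'un
fibr\'e vectoriel holomorphe semi-positif au-dessus d'une vari\'et\'e
k\"ahl\'erienne compl\`ete, Ann. Sci. \'Ecole Norm. Sup. 15 (1982).

\bibitem{EI} A. Eskenazis and P. Ivanisvili, Sharp growth of the
Ornstein-Uhlenbeck operator on Gaussian tail spaces, arXiv:2011.01359.

\bibitem{GU} A. E. Gatto and W. Urbina, On Gaussian Lipschitz spaces and the
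boundedness of fractional integrals and fractional derivatives on them,
Quaest. Math. 38 (2015).

\bibitem{Ho} L. H\"ormander, $L^2$ estimates and existence theorems for the
$\db$ operator, Acta Math. 113 (1965).

\bibitem{KLS} R. Kannan, L. Lov\'asz and M. Simonovits, Isoperimetric problems
for convex bodies and a localization lemma, Discrete Comput. Geom. 13 (1995).

\bibitem{KP} B. Klartag and E. Putterman, Spectral monotonicity under Gaussian
convolution, Ann. Fac. Sci. Toulouse Math. 32 (2023), 939--967.

\bibitem{KOS} A. Klivans, R. O'Donnell and R. Servedio, Learning geometric
concepts via Gaussian surface area, Proc. 49th IEEE FOCS, 2008.

\bibitem{LS} L. Liu and P. Sj\"ogren, A characterization of the Gaussian
Lipschitz space and sharp estimates for the Ornstein-Uhlenbeck Poisson kernel,
arXiv:1401.4288.

\bibitem{Lu} D. S. Lubinsky, A survey of weighted polynomial approximation
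with exponential weights, Surv. Approx. Theory 3 (2007).

\bibitem{MN} M. Mendel and A. Naor, Nonlinear spectral calculus and
super-expanders, Publ. Math. IH\'ES 119 (2014).

\bibitem{Me} P.-A. Meyer, Transformations de Riesz pour les lois gaussiennes,
S\'eminaire de Probabilit\'es XVIII, Lecture Notes in Math. 1059, 1984.

\bibitem{PW} L. E. Payne and H. F. Weinberger, An optimal Poincar\'e
inequality for convex domains, Arch. Rational Mech. Anal. 5 (1960).

\bib
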